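\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Rigidity of Fuchsian groups in class $C^2$]{Differentiable rigidity of Fuchsian groups in class $C^2$ and the Goncharov--Shen potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an action of a closed surface group on the circle by $C^2$ diffeomorphisms with maximal Euler number is $C^2$-conjugate to a Fuchsian action. This answers a question left open by Ghys, who proved the corresponding statement in class $C^3$. Rigidity persists, with a $C^1$ conjugacy, when the derivatives are absolutely continuous or lie in the little Zygmund class. It fails when they only have bounded variation: the Goncharov--Shen potentials of Hitchin representations give counterexamples. The proof replaces the Schwarzian derivative by an additive potential and a splitting of horocycles. We apply the same method to show that, up to orbit equivalence and finite covers, only the algebraic Anosov flows in dimension three have a weak stable foliation homeomorphic to a $C^2$ foliation.
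\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to prove Ghys's differentiable rigidity theorem for Fuchsian groups \cite{Gh93} in class $C^2$, and to see how much further the regularity can be lowered. We work with a substitute for horocycle length which makes sense for $C^1$ maps. Our use of it resembles the use that Huang and Sun \cite{HS} make of the Goncharov--Shen potential \cite{GS15}.

Throughout, $\Gamma$ is the fundamental group of a closed oriented surface $S$ of genus at least two, and $\T=\R/\mathbb{Z}$. An \emph{action} is a homomorphism from $\Gamma$ to the group of orientation-preserving homeomorphisms of $\T$. By the Milnor--Wood inequality its Euler number is at most $|\chi(S)|$ in absolute value, and the action is \emph{maximal} if equality holds. The basic examples are the \emph{Fuchsian actions} on $\RP^1\cong\T$, given by discrete faithful representations into $\PSL_2(\R)$.

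\subsection{The classical rigidity theorems}

Goldman \cite{Go88} showed that maximal actions by M\"obius transformations are Fuchsian. Matsumoto extended this to homeomorphisms.

\begin{thm*}[Matsumoto \cite{Ma87}]
For every maximal action there is a continuous, weakly monotone, degree one map $\T\to\RP^1$ which intertwines it with a Fuchsian action.
\end{thm*}

For actions of class $C^2$, Ghys \cite{Gh87} proved that this map is a homeomorphism. With one more derivative he obtained much more.

\begin{thm*}[Ghys \cite{Gh93}]
For $3\leq r\leq\infty$, every maximal action of class $C^r$ is $C^r$-conjugate to a Fuchsian action.
\end{thm*}

\subsection{Rigidity in class $C^2$}

Ghys's proof passes through Anosov flows and the Schwarzian derivative, and it does not cover $r=2$. The question of whether the theorem holds in class $C^2$ is recorded, for instance, in Navas's problem list \cite{Na18}. To our knowledge it has remained open. We answer it.

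\begin{thm}[$C^2$ rigidity, Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:regularity}]\label{thm:A}
Every maximal action of class $C^2$ is $C^2$-conjugate to a Fuchsian action.
\end{thm}

\subsection{Rigidity below class $C^2$}

Let $f$ be an orientation-preserving $C^1$ diffeomorphism and put $u=\log f'$. We say that $f$ is of class $C^{1+\mathrm{ac}}$ if $u$ is absolutely continuous, and of class $C^{1+\mathrm{bv}}$ if $u$ has bounded variation. We say that $f$ is of class $C^{1+\mathrm{Z}}$ (Zygmund) if
\[
\sup_y|u(y+t)+u(y-t)-2u(y)|=O(t)\qquad(t\to0^+),
\]
and of class $C^{1+\mathrm{z}}$ (little Zygmund) if this quantity is $o(t)$. Thus
\[
C^2\subset C^{1+\mathrm{ac}}\subset C^{1+\mathrm{bv}}
\qquad\text{and}\qquad
C^2\subset C^{1+\mathrm{z}}\subset C^{1+\mathrm{Z}}.
\]

\begin{thm}[Low regularity, Theorems~\ref{thm:minimal}, \ref{thm:rigidity} and Proposition~\ref{prop:regularity}]\label{thm:B}
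A maximal action is conjugate to a Fuchsian action
\begin{enumerate}
\item by a $C^{1+\mathrm{ac}}$ diffeomorphism, if it is of class $C^{1+\mathrm{ac}}$;
\item by a $C^1$ diffeomorphism, if it is of class $C^{1+\mathrm{z}}$, or of class $C^{1+\mathrm{bv}}$ and $C^{1+\mathrm{Z}}$ simultaneously;
\item by a homeomorphism, if it is of class $C^{1+\mathrm{bv}}$ or of class $C^{1+\mathrm{Z}}$.
\end{enumerate}
\end{thm}

\begin{rmk}
No expansion or hyperbolicity is assumed. We prove these results for all actions which are semi-conjugate to a lift of a Fuchsian action to a finite cover of $\RP^1$. By work of Mann and Mann--Wolff \cite{Man15,MW}, these are exactly the actions which are rigid among actions by homeomorphisms.
\end{rmk}

\subsection{Hitchin representations and sharpness}

Differentiable rigidity is known to fail in class $C^{1+\mathrm{Z}}$: the boundary actions of metrics of variable negative curvature have this regularity, by Hurder and Katok \cite{HK90}. We show that it also fails at the last step of the other chain of inclusions.

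\begin{thm}[Failure in class $C^{1+\mathrm{bv}}$, Theorem~\ref{thm:hitchin}]\label{thm:C}
Every Hitchin representation $\Gamma\to\PSL_n(\R)$ defines a maximal action of class $C^{1+\mathrm{bv}}$. Already for $n=3$, some of these actions are not $C^1$-conjugate to any Fuchsian action.
\end{thm}

\subsection{Application to Anosov foliations}

The suspension of a Fuchsian action is the weak stable foliation of a geodesic flow. Our argument applies to the weak stable foliation of any Anosov flow in dimension three.

\begin{thm}[Smoothable Anosov foliations, Theorem~\ref{thm:anosov}]\label{thm:D}
Suppose that the weak stable foliation of a smooth Anosov flow on a closed $3$-manifold is homeomorphic to a foliation of class $C^2$. Then, up to finite covers, the flow is orbit equivalent to a suspension or to the geodesic flow of a hyperbolic surface.
\end{thm}

For flows whose weak foliations are themselves of class $C^2$, this is due to Ghys \cite{Gh93}. Here the homeomorphism is arbitrary, so the $C^2$ structure is not assumed to be related to the hyperbolicity of the flow. We construct a transverse projective structure, and then apply a theorem of Barbot \cite{Ba95}.

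\subsection{Potentials, and relation to earlier work}

McShane's identity \cite{Mc98} comes from cutting a horocycle into intervals. Huang and Sun \cite{HS} run this argument where there is no hyperbolic metric. They replace horocycle length by the Goncharov--Shen potential $P(x;y,z)$, which is additive in $(y,z)$, and they split it ever more finely. Quotients of potentials satisfy one cocycle identity fewer than cross ratios. In effect, each boundary point $x$ puts its own coordinate on the rest of the circle.

We look at a differentiable action in the same way. Group elements escaping towards $x$ produce a potential in the limit; in the Hitchin case this recovers the Goncharov--Shen potential (Remark~\ref{rmk:recover}). Rigidity means that the resulting projective structure does not depend on $x$. To compare two points $x$ and $x'$, we split a long horocyclic arc running between them into unit segments. Each segment contributes one error term, attached to an interval of the circle, and these intervals have bounded overlap. The proof of Theorem~\ref{thm:A} takes the viewpoint of one coordinate for each boundary point from \cite{HS}, but uses none of the identities proved there.

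Several other ingredients have precedents. Cross ratio distortion is a standard replacement for the Schwarzian derivative in one-dimensional dynamics \cite{dMvS}, and our notion of finite projective variation is a variant of the condition used by Hu and Sullivan \cite{HuS} for Denjoy's theorem. Pinto and Rand \cite{PR05} prove rigidity for hyperbolic sets of surface diffeomorphisms by summing small cross ratio distortions along a holonomy. Filimonov and Kleptsyn \cite{FK14} obtain invariant projective structures for analytic groups from sums of Schwarzian derivatives and connectedness at infinity; see also Deroin \cite{De20}. The arguments of \cite{PR05} and \cite{FK14} are the closest to ours that we know.

\subsection{Section overview and reading guide}

In \S\ref{sec:prelim} we fix notation, and in \S\ref{sec:variation} we estimate projective distortion in each regularity class. In \S\ref{sec:potential} we use potentials to recover coordinates from limits of $\lambda$-lengths. Theorems~\ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:rigidity}, Theorem~\ref{thm:C} in \S\ref{sec:hitchin} and Theorem~\ref{thm:D} in \S\ref{sec:applications}. Higher Teichm\"uller theory is needed only in \S\ref{sec:hitchin}.

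\section{Preliminary}\label{sec:prelim}

\subsection{Geometric actions}

\begin{defn}[Geometric action]\label{defn:geometric}
An action is \emph{geometric of degree $k\geq1$} if $\Gamma$ can be realized as a cocompact lattice of orientation-preserving isometries of $\HH$ in such a way that there is a continuous, weakly monotone, equivariant map
\[
h:\T\to\partial\HH
\]
of degree $k$.
\end{defn}

By Matsumoto's theorem, maximal actions are geometric of degree one. Geometric actions are faithful, since $h$ is onto. We use the same letter for an element of $\Gamma$ acting on $\T$ and on $\HH\cup\partial\HH$. We fix a point $o\in\HH$, and a number $R$ such that every point of $\HH$ lies within $R$ of $\Gamma o$. A sequence $(g_i)$ in $\Gamma$ \emph{escapes to} $x\in\partial\HH$ if $g_i^{-1}o\to x$. In that case the diameter of $g_iY$ tends to zero for every compact set $Y\subset\partial\HH\setminus\{x\}$.

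\subsection{$\lambda$-lengths and distortion}

An \emph{arc} is a closed, non-degenerate, proper subinterval of $\T$. We identify it with an interval of $\R$. A \emph{coordinate} on an interval $J$ is a $C^1$ map $J\to\R$ whose derivative does not vanish. A $C^1$ diffeomorphism of $\T$ restricts to a coordinate on each arc, well defined up to an additive constant.

\begin{defn}[$\lambda$-length and distortion]
For a coordinate $f$ on $J$ and distinct $y,z\in J$, set
\[
\lambda_f(y,z):=\frac{|f(z)-f(y)|}{\sqrt{f'(y)f'(z)}},
\qquad
c_f(y,z):=\log\frac{\lambda_f(y,z)}{|z-y|}.
\]
Setting $c_f(y,y):=0$ makes $c_f$ continuous on $J\times J$. We write $\|\cdot\|_J$ for the supremum norm on $J\times J$.
\end{defn}

Up to normalization, $\lambda_f(y,z)$ is Penner's $\lambda$-length \cite{Pe87} between the horocycles in the upper half-plane which are based at $f(y)$ and $f(z)$ and have Euclidean diameters $|f'(y)|$ and $|f'(z)|$. The chain rule gives
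\begin{equation}\label{eq:cocycle}
c_{f\circ g}(y,z)=c_f(gy,gz)+c_g(y,z),
\qquad\text{so}\qquad
\|c_{f\circ g}-c_g\|_J=\|c_f\|_{gJ}.
\end{equation}
For $y_1<y_2<y_3<y_4$ we have
\begin{equation}\label{eq:crossratio}
\frac{|fy_2-fy_1|\,|fy_4-fy_3|}{|fy_3-fy_2|\,|fy_4-fy_1|}
=\frac{\lambda_f(y_1,y_2)\,\lambda_f(y_3,y_4)}{\lambda_f(y_2,y_3)\,\lambda_f(y_1,y_4)}.
\end{equation}
Hence $f$ changes this cross ratio by a factor of at most $e^{4\|c_f\|_J}$. It also follows that two coordinates with $c_f=c_g$ differ by postcomposition with a M\"obius transformation.

\section{Properties of projective distortion}\label{sec:variation}

In this section $f$ is an orientation-preserving $C^1$ diffeomorphism of $\T$, and $u=\log f'$.

\begin{defn}[Projective variation]
For $0<\delta\leq1$, let
\[
V_f(\delta):=\sup\sum_i\|c_f\|_{J_i},
\]
where the supremum is over finite families of disjoint arcs $J_i$ of length at most $\delta$. We say that $f$ has \emph{finite projective variation} if $V_f(1)<\infty$, and \emph{vanishing projective variation} if $V_f(\delta)\to0$ as $\delta\to0$. An action by $C^1$ diffeomorphisms has one of these properties if all its elements do.
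\end{defn}

Let $E_J(u)$ be the distance, in the supremum norm on $J$, from $u$ to the affine functions. Let $\osc_Ju=\max_Ju-\min_Ju$.

\begin{lem}\label{lem:distortion}
For every arc $J$,
\[
\|c_f\|_J\leq\osc_Ju
\qquad\text{and}\qquad
\|c_f\|_J\leq2E_J(u)+(\osc_Ju)^2.
\]
\end{lem}

\begin{proof}
Writing $\langle\cdot\rangle$ for the mean over $[y,z]\subset J$, we have
\[
c_f(y,z)=\log\langle e^u\rangle-\tfrac12\bigl(u(y)+u(z)\bigr).
\]
Both terms lie between $\min_Ju$ and $\max_Ju$, which gives the first bound. By Jensen's inequality and Hoeffding's lemma, $0\leq\log\langle e^u\rangle-\langle u\rangle\leq\frac18(\osc_Ju)^2$. The quantity $\langle u\rangle-\frac12(u(y)+u(z))$ does not change when an affine function is subtracted from $u$, so its absolute value is at most $2E_J(u)$.
\end{proof}

A disjoint family contains at most $1/\delta$ arcs longer than $\delta$. So by the first bound, vanishing projective variation implies finite projective variation. The lemma holds, with the same proof, for coordinates on intervals. In particular, for a $C^2$ coordinate $f$,
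\begin{equation}\label{eq:C2}
\|c_f\|_J=o(|J|)\quad\text{as }|J|\to0,\text{ uniformly for $J$ in a compact set.}
\end{equation}

\begin{prop}\label{prop:classes}
\leavevmode
\begin{enumerate}
\item If $f$ is of class $C^{1+\mathrm{bv}}$ or $C^{1+\mathrm{Z}}$, then it has finite projective variation.
\item If $f$ is of class $C^{1+\mathrm{ac}}$, or $C^{1+\mathrm{z}}$, or both $C^{1+\mathrm{bv}}$ and $C^{1+\mathrm{Z}}$, then it has vanishing projective variation.
\end{enumerate}
\end{prop}

\begin{proof}
If $u$ has bounded variation, the first bound of Lemma~\ref{lem:distortion} gives $V_f(1)\leq\Var u$.

Suppose that $u$ is absolutely continuous. Given $\varepsilon>0$, choose a continuous function $v$ with $\|u'-v\|_{L^1}<\varepsilon$. Then
\[
E_J(u)\leq\int_J|u'-v|+|J|\osc_Jv.
\]
Moreover $\sum_i(\osc_{J_i}u)^2\leq\Var u\cdot\max_i\osc_{J_i}u$ for disjoint arcs $J_i$. The second bound of the lemma gives $\limsup_{\delta\to0}V_f(\delta)\leq2\varepsilon$.

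Now suppose that $u$ is a Zygmund function. Subtract from $u$ the affine function which agrees with it at the ends of $J$, and call the difference $v$. Let $y$ be a point where $|v|$ is maximal, and let $t$ be its distance to the nearer end of $J$. One of $v(y\pm t)$ is zero, so
\[
E_J(u)\leq|v(y)|\leq|v(y+t)+v(y-t)-2v(y)|=|u(y+t)+u(y-t)-2u(y)|.
\]
Thus $E_J(u)=O(|J|)$, and $E_J(u)=o(|J|)$ uniformly in the little Zygmund case. Continuous Zygmund functions have modulus of continuity $O(t\log\frac1t)$ \cite[Chapter~II]{Zy}, so $(\osc_Ju)^2=o(|J|)$ uniformly. Put
\[
\eta_\delta(y):=\sup\bigl\{\|c_f\|_J/|J|\;:\;y\in\operatorname{int}J,\ |J|\leq\delta\bigr\}.
\]
These functions are lower semicontinuous and uniformly bounded, and $V_f(\delta)\leq\int\eta_\delta$. So $V_f(1)<\infty$. In the little Zygmund case $\eta_\delta\to0$ uniformly. In any case $\eta_\delta(y)\to0$ wherever $u$ is differentiable. If $u$ also has bounded variation, this is almost everywhere, and $V_f(\delta)\to0$ by dominated convergence.
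\end{proof}

\section{Potentials}\label{sec:potential}

For $\operatorname{SL}_2$, the Goncharov--Shen potential of a decorated ideal triangle is the length of a horocyclic segment. Penner's formula expresses it in $\lambda$-lengths.

\begin{defn}[Potential of a coordinate]
For an increasing coordinate $f$ and points $x<y<z$, set
\[
P_f(x;y,z):=\frac{\lambda_f(y,z)}{\lambda_f(x,y)\,\lambda_f(x,z)}
=\frac{f'(x)}{f(y)-f(x)}-\frac{f'(x)}{f(z)-f(x)}.
\]
\end{defn}

The second expression shows that the potential is additive:
\begin{equation}\label{eq:additive}
P_f(x;y,t)=P_f(x;y,z)+P_f(x;z,t)\qquad(x<y<z<t).
\end{equation}
The first expression shows that it passes to limits of $\lambda$-lengths, even when the coordinates themselves degenerate.

\begin{lem}[Limits of $\lambda$-lengths]\label{lem:potential}
Let $f_i$ be coordinates on a compact interval $J$, and suppose that $c_{f_i}$ converges uniformly to $c$. Then there is an increasing coordinate $p$ on the interior of $J$ with $c_p=c$.
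\end{lem}

\begin{proof}
We may assume that the $f_i$ are increasing. Let $x$ be the left end of $J$. For $x<y<z$ put
\[
\lambda(y,z):=|z-y|\,e^{c(y,z)},
\qquad
P(x;y,z):=\frac{\lambda(y,z)}{\lambda(x,y)\,\lambda(x,z)}.
\]
Then $P=\lim P_{f_i}$ satisfies \eqref{eq:additive}. So $P(x;y,z)=p(z)-p(y)$ for some function $p$. As $c$ is continuous and vanishes on the diagonal, $p$ is differentiable, with
\[
p'(y)=\lambda(x,y)^{-2}.
\]
This is continuous and positive. Finally, $\lambda_p(y,z)=P(x;y,z)\lambda(x,y)\lambda(x,z)=\lambda(y,z)$.
\end{proof}

\section{Rigidity of geometric actions}\label{sec:rigidity}

\subsection{Structure of the proof}

Fix a geometric action by $C^1$ diffeomorphisms, with $h$ as in Definition~\ref{defn:geometric}. Call an arc $J$ \emph{short} if $h(J)\neq\partial\HH$. We study $c_{g_i}$ on $J$ when $(g_i)$ escapes to a point outside $h(J)$. There are three steps.

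\begin{description}
\item[Step 1] We cut horocycles into unit segments and attach to each segment an image of $J$. The images attached to one horocycle have bounded overlap.
\item[Step 2] We sum the distortion over these images. The sum is bounded if the projective variation is finite, and tends to zero if it vanishes.
\item[Step 3] In the second case the limit of $c_{g_i}$ is independent of the sequence. Its potentials form an invariant projective structure on $\T$.
\end{description}

\subsection{Step 1: splitting horocycles}\label{sec:step1}

Let $J$ be a short arc. Identify $\HH$ with the upper half-plane in such a way that $h(J)$ is disjoint from $[0,1]$. For $n\geq0$ and $0\leq j<2^n$, put
\[
K_{n,j}:=[\,j2^{-n},(j+1)2^{-n}\,],
\qquad
m_{n,j}:=2^{-n}\bigl(j+\sqrt{-1}\,\bigr).
\]
For fixed $n$, the points $m_{n,j}$ cut the horocyclic arc at height $2^{-n}$ above $[0,1]$ into segments of length one. Choose $g_{n,j}\in\Gamma$ with $d(g_{n,j}m_{n,j},o)\leq R$.

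\begin{lem}[Bounded overlap]\label{lem:overlap}
There is a number $N$ such that, for every $n$, each point of $\T$ lies in $g_{n,j}J$ for at most $N$ values of $j$. Moreover, the visual diameter of $h(g_{n,j}J)$ tends to zero as $n\to\infty$, uniformly in $j$.
\end{lem}

\begin{proof}
All bounds below are independent of $n$ and $j$. Write $m=m_{n,j}$ and $g=g_{n,j}$, and let $y\in h(J)$. The point $m$ lies in the closed unit square, which is a compact subset of $\HH\cup\partial\HH$ disjoint from $h(J)$. So the ray from $m$ to $y$ passes at bounded distance from $o$. Since $d(m,o)=n\log2+O(1)$, the point at time $n\log2$ on this ray is at bounded distance from $o$.

Now apply $g$. The rays from $gm$ and from $o$ to $gy$ stay within $R$ of each other. Hence
\begin{quote}
$go$ is at bounded distance from the point at time $n\log2$ on the ray from $o$ to $gy$.
\end{quote}
As this holds for all $y\in h(J)$, the set $gh(J)=h(gJ)$ has visual diameter $O(2^{-n})$. It also shows that a given boundary point lies in $h(gJ)$ for a bounded number of the elements $g=g_{n,j}$, because $\Gamma$ is discrete. Finally, each element of $\Gamma$ equals $g_{n,j}$ for a bounded number of $j$, because the points $m_{n,j}$ are uniformly separated.
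\end{proof}

A finite family of arcs which covers no point more than $N$ times is a union of at most $2N$ disjoint families. Indeed, at most $N$ of the arcs contain $0$, and the others are intervals of a line, which can be coloured greedily with $N$ colours. So if $\delta_n:=\max_j|g_{n,j}J|$, then
\begin{equation}\label{eq:sum}
\sum_j\|c_s\|_{g_{n,j}J}\leq2N\,V_s(\delta_n)\qquad\text{for every }s\in\Gamma.
\end{equation}

\subsection{Step 2: summing the distortion}

We isolate the summation, since it will be used three times. Suppose that for each $n\geq0$ a compact interval $K$ is cut into finitely many consecutive closed intervals $K_{n,j}$. Call $(n',j')$ a \emph{neighbour} of $(n,j)$ if $n'\in\{n,n+1\}$ and $K_{n',j'}$ meets $K_{n,j}$.

\begin{lem}[Splitting lemma]\label{lem:splitting}
Suppose that $|K_{n,j}|\leq C\theta^n|K|$, where $\theta<1$. Let $v_{n,j}$ be vectors in a seminormed space, and let $\varepsilon_{n,j}\geq0$ satisfy
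\[
\|v_{n',j'}-v_{n,j}\|\leq\varepsilon_{n,j}\quad\text{whenever $(n',j')$ is a neighbour of $(n,j)$.}
\]
Put $\sigma_n:=\sum_j\varepsilon_{n,j}$ and $\bar v_n:=\sum_j\frac{|K_{n,j}|}{|K|}v_{n,j}$. Then
\[
\|v_{n,j}-\bar v_n\|\leq\sigma_n
\qquad\text{and}\qquad
\|\bar v_{n+1}-\bar v_n\|\leq C\theta^n\sigma_n.
\]
In particular, if $(\sigma_n)$ is bounded, then $(\bar v_n)$ is a Cauchy sequence and the $v_{n,j}$ are bounded.
\end{lem}

\begin{proof}
Passing through consecutive indices gives $\|v_{n,j}-v_{n,j'}\|\leq\sigma_n$ for all $j,j'$. Averaging over $j'$ gives the first inequality. The second follows from
\[
\bar v_{n+1}-\bar v_n=\sum_{j,j'}\frac{|K_{n,j}\cap K_{n+1,j'}|}{|K|}\,(v_{n+1,j'}-v_{n,j}),
\]
since the right side has norm at most $\sum_j\varepsilon_{n,j}|K_{n,j}|/|K|$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $J$ be a short arc, and let $(g_i)$ escape to a point $x\notin h(J)$.
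\begin{enumerate}
\item If the action has finite projective variation, then $\sup_i\|c_{g_i}\|_J<\infty$.
\item If the action has vanishing projective variation and $h$ is a covering map, then $c_{g_i}$ converges uniformly on $J\times J$. The limit $c^J$ depends neither on $x$ nor on the sequence.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x'$ be any other point outside $h(J)$. The complement of $h(J)$ is an open interval, so in \S\ref{sec:step1} we may choose the half-plane model so that $x,x'\in(0,1)$.

If $(n',j')$ is a neighbour of $(n,j)$, then $d(m_{n,j},m_{n',j'})$ is bounded. So $g_{n',j'}g_{n,j}^{-1}$ belongs to a fixed finite set $F\subset\Gamma$. By \eqref{eq:cocycle}, Lemma~\ref{lem:splitting} applies in the Banach space $C(J\times J)$ with
\[
v_{n,j}=c_{g_{n,j}},
\qquad
\varepsilon_{n,j}=\sum_{s\in F}\|c_s\|_{g_{n,j}J}.
\]
By \eqref{eq:sum},
\[
\sigma_n\leq2N\sum_{s\in F}V_s(\delta_n).
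\]
In case (1) this is bounded, so the $v_{n,j}$ are bounded. In case (2), Lemma~\ref{lem:overlap} gives $\delta_n\to0$, because $h$ is a covering map. Hence $\sigma_n\to0$, and $v_{n,j}$ converges to $\lim\bar v_n$ as $n\to\infty$, uniformly in $j$.

For large $i$, the point $g_i^{-1}o$ is at bounded distance from some $m_{n_i,j_i}$, where $n_i\to\infty$. Thus $g_i=s_ig_{n_i,j_i}$ with $s_i$ in a finite set, and
\[
\|c_{g_i}-v_{n_i,j_i}\|_J\leq V_{s_i}(\delta_{n_i}).
\]
This proves (1), and shows in case (2) that $c_{g_i}\to\lim\bar v_n$. The same limit is obtained for every sequence escaping to $x$ or to $x'$.
\end{proof}

The first part already rules out intervals collapsed by $h$.

\begin{thm}[Topological rigidity]\label{thm:minimal}
If a geometric action has finite projective variation, then $h$ is a covering map.
\end{thm}

\begin{proof}
Otherwise there is a maximal arc $G$ on which $h$ is constant. Fix $z\in G$. Choose $g_i\in\Gamma$ with $g_io$ within $R$ of the point at time $i$ on the ray from $o$ to $h(z)$. The ray from $g_i^{-1}o$ to $h(g_i^{-1}z)$ then passes within $R$ of $o$. After passing to a subsequence, $(g_i)$ escapes to a point $x$, and $g_i^{-1}z$ converges to a point $z'$ with $h(z')\neq x$.

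Choose points $y_1<y_2<z'<y_3<y_4$ at which $h$ takes five distinct values, and such that $J=[y_1,y_4]$ satisfies $x\notin h(J)$. For large $i$ we have $g_i^{-1}G\subset(y_2,y_3)$. The diameter of $h(g_iJ)=g_ih(J)$ tends to zero, so by maximality of $G$ the arcs $g_iJ\supset G$ converge to $G$. Therefore $g_iy_1$ and $g_iy_2$ tend to one end of $G$, while $g_iy_3$ and $g_iy_4$ tend to the other. The cross ratio \eqref{eq:crossratio} with $f=g_i$ thus tends to zero. This contradicts Proposition~\ref{prop:limit}(1).
\end{proof}

\subsection{Step 3: the invariant projective structure}

\begin{thm}[Differentiable rigidity]\label{thm:rigidity}
Suppose that a geometric action of degree $k$ has vanishing projective variation. Then there are a discrete faithful representation $\rho:\Gamma\to\PSL_2(\R)$ and a local $C^1$ diffeomorphism $H:\T\to\RP^1$ of degree $k$ such that
\[
H\circ\gamma=\rho(\gamma)\circ H\qquad\text{for all }\gamma\in\Gamma.
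\]
\end{thm}

\begin{proof}
By Theorem~\ref{thm:minimal}, $h$ is a covering map, so Proposition~\ref{prop:limit}(2) defines $c^J$ for each short arc $J$. By Lemma~\ref{lem:potential}, $c^J=c_{p_J}$ for an increasing coordinate $p_J$ on the interior of $J$. If $J'\subset J$, then $c^{J'}$ is the restriction of $c^J$. Hence the coordinates $p_J$ differ locally by M\"obius transformations, and form a projective atlas on $\T$.

This atlas is invariant. Indeed, if $(g_i)$ escapes to $x\notin h(J)$, then $(g_i\gamma)$ escapes to $\gamma^{-1}x\notin h(\gamma^{-1}J)$. Passing to the limit in \eqref{eq:cocycle} gives
\[
c^{\gamma^{-1}J}(y,z)=c^J(\gamma y,\gamma z)+c_\gamma(y,z)=c_{p_J\circ\gamma}(y,z).
\]
So $p_J\circ\gamma$ and $p_{\gamma^{-1}J}$ differ by a M\"obius transformation.

Let $\widetilde\Gamma$ be the group of all lifts to $\R$ of elements of $\Gamma$, and let $T\in\widetilde\Gamma$ be the unit translation. The developing map of the atlas is an increasing $C^1$ embedding of $\R$ into the universal cover of $\RP^1$. It is equivariant for an injective homomorphism $\widetilde\Gamma\to\widetilde{\PSL}_2(\R)$. Let $\rho:\widetilde\Gamma\to\PSL_2(\R)$ be the projection of this homomorphism.

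The element $T$ is central, and non-trivial elements of $\PSL_2(\R)$ have abelian centralizers. If $\rho(T)\neq1$, then $\widetilde\Gamma$ would therefore be solvable, which is impossible since it surjects onto $\Gamma$. Hence $\rho$ descends to $\Gamma$, and the developing map descends to an equivariant local $C^1$ diffeomorphism $H:\T\to\RP^1$, of some degree $k'$.

Let $\gamma\neq1$. Since $h$ is a covering map of degree $k$, the element $\gamma^k$ has exactly $2k$ fixed points in $\T$, alternately attracting and repelling. So $\rho(\gamma)^k$ has an attracting fixed point and is hyperbolic. Its lift $\gamma^k$ then has $2k'$ fixed points, whence $k'=k$. Thus $\rho$ is faithful, and its image is a non-abelian group all of whose non-trivial elements are hyperbolic. Such a group is discrete \cite[\S8.3]{Be83}.
\end{proof}

\subsection{Regularity of the conjugacy}

\begin{prop}\label{prop:regularity}
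In Theorem~\ref{thm:rigidity}, if the action is of class $C^2$, then so is $H$. If the action is of class $C^{1+\mathrm{ac}}$, then so is $H$.
\end{prop}

\begin{proof}
Identify $\RP^1$ smoothly with $\T$ and let $w=\log H'$, a continuous function. Differentiating the conjugacy equation gives
\[
\psi_\gamma:=w-w\circ\gamma=\log\gamma'-\bigl(\log\rho(\gamma)'\bigr)\circ H.
\]
The last term is $C^1$. So $\psi_\gamma$ is $C^1$ in the first case and absolutely continuous in the second.

Consider the first case. Each point of $\T$ has a compact neighbourhood $J$ contained in the basin of an attracting fixed point of some $\gamma\in\Gamma$. As $H$ is a local $C^1$ diffeomorphism and $\rho(\gamma)$ is hyperbolic, $(\gamma^n)'$ tends to zero exponentially fast on $J$. We have
\[
w=w\circ\gamma^n+\sum_{i=0}^{n-1}\psi_\gamma\circ\gamma^i.
\]
On $J$, the first term converges to a constant, and the derivative of the sum converges uniformly. So $w$ is $C^1$.

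In the second case, let $J$ be a short arc, and take $g_{n,j}$ and $F$ as in the proof of Proposition~\ref{prop:limit}. Equip the absolutely continuous functions on $J$ with the total variation seminorm. Since $\psi_{sg}-\psi_g=\psi_s\circ g$, Lemma~\ref{lem:splitting} applies with
\[
v_{n,j}=\psi_{g_{n,j}}|_J,
\qquad
\varepsilon_{n,j}=\sum_{s\in F}\Var_{g_{n,j}J}\psi_s.
\]
By Lemma~\ref{lem:overlap}, $\sigma_n\leq N\sum_{s\in F}\Var\psi_s$. Hence the derivatives of the averages $\bar v_n$ converge in $L^1(J)$. On the other hand,
\[
\osc_J(w-\bar v_n)\leq\max_j\osc_{g_{n,j}J}w\longrightarrow0.
\]
So $w$ is absolutely continuous on $J$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:B}]
A maximal action is geometric of degree one. By Proposition~\ref{prop:classes}(1) and Theorem~\ref{thm:minimal}, $h$ is a homeomorphism under the hypotheses of Theorem~\ref{thm:B}(3). In the other cases, Proposition~\ref{prop:classes}(2) and Theorem~\ref{thm:rigidity} give a $C^1$ diffeomorphism $H$ which conjugates the action to a Fuchsian action. Proposition~\ref{prop:regularity} gives its regularity.
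\end{proof}

\section{Goncharov--Shen potentials and actions of class $C^{1+\mathrm{bv}}$}\label{sec:hitchin}

Let $\rho:\Gamma\to\PSL_n(\R)$ be a Hitchin representation. The case $n=2$ is Fuchsian, so we take $n\geq3$. We use the following results of Labourie \cite{La06,La07}. For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real, with moduli $a_1>\dots>a_n$. There is a continuous equivariant flag curve $\xi=(\xi^1,\dots,\xi^{n-1})$ on $\partial\Gamma$, which sends distinct points to transverse flags and attracting fixed points to attracting flags. The image $\mathcal{C}$ of $\xi^1$ is a $C^1$ curve in $\RP^{n-1}$, with tangent lines $\xi^2$. We identify $\mathcal{C}$ with $\partial\Gamma$, and write
\[
\ell_1(\gamma):=\log(a_1/a_2)
\]
for the first simple root length. The action on $\mathcal{C}$ and its relation to $\ell_1$ were used by Potrie and Sambarino \cite{PS17}. What we need here is bounded variation.

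\begin{thm}\label{thm:hitchin}
In a suitable parametrization of $\mathcal{C}$, the action of $\Gamma$ is maximal and of class $C^{1+\mathrm{bv}}$. Each $\gamma\neq1$ has derivative $e^{-\ell_1(\gamma)}$ at its attracting fixed point. If $\ell_1(\gamma)\neq\ell_1(\gamma^{-1})$ for some $\gamma$, then this action is not $C^1$-conjugate to a Fuchsian action. Such representations exist for $n=3$.
\end{thm}

\begin{proof}
The action is topologically conjugate to the action on $\partial\Gamma$, so it is maximal. For $x\in\mathcal{C}$, choose linear forms $\alpha_x,\beta_x$ with
\[
\ker\alpha_x=\xi^{n-1}(x),
\qquad
\ker\alpha_x\cap\ker\beta_x=\xi^{n-2}(x),
\]
and let $p_x$ be the function $\beta_x/\alpha_x$ on $\mathcal{C}\setminus\{x\}$. Then $p_x(z)-p_x(y)$ is the first Goncharov--Shen potential $P_1(x;y,z)$ of \cite[\S4.1]{HS}, for a decoration of the flag $\xi(x)$. The function $p_x$ is well defined up to affine maps. In particular, $p_{\gamma x}\circ\gamma$ is an affine function of $p_x$.

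Let $v$ be a local lift to $\R^n$ of a regular $C^1$ parametrization of $\mathcal{C}$. Then
\[
p_x'=\frac{(\alpha_x\wedge\beta_x)(v,v')}{\alpha_x(v)^2}.
\]
This does not vanish, because $\xi^{n-2}(x)$ is transverse to $\xi^2(y)$ for $y\neq x$. So $p_x$ is a coordinate, and for $z\neq x$,
\begin{equation}\label{eq:transition}
\log\left|\frac{dp_z}{dp_x}\right|
=\log\left|\frac{(\alpha_z\wedge\beta_z)(v,v')}{(\alpha_x\wedge\beta_x)(v,v')}\right|
-2\log\left|\frac{\alpha_z(v)}{\alpha_x(v)}\right|.
\end{equation}
Consider two points $y\neq y'$ in the same component of $\mathcal{C}\setminus\{x,z\}$. The increments between them of the two logarithms on the right are, up to sign, the logarithms of the cross ratios
\[
\mathbb{B}_k(z,x,y,y')=
\frac{\xi^{n-k}(z)\wedge\xi^k(y)}{\xi^{n-k}(z)\wedge\xi^k(y')}\cdot
\frac{\xi^{n-k}(x)\wedge\xi^k(y')}{\xi^{n-k}(x)\wedge\xi^k(y)},
\qquad k=2,1.
\]
For Hitchin representations these cross ratios are ordered: they exceed $1$ on cyclically ordered quadruples \cite{FG06,MZ19}; see also \cite[\S7.1]{HS}. So the increments are non-zero, and both logarithms are monotone on each component. Thus \eqref{eq:transition} has locally bounded variation.

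Fix $x_0\neq x_1$, and a $C^1$ function $\chi:\mathcal{C}\to[0,1]$ equal to $0$ near $x_0$ and to $1$ near $x_1$. Parametrize $\mathcal{C}$ by $\T$, proportionally to the length element
\[
ds=\chi\,|dp_{x_0}|+(1-\chi)\,|dp_{x_1}|.
\]
For every $x$, the function $\log|dp_x/ds|$ then has locally bounded variation away from $x$. Since $p_{\gamma x}\circ\gamma$ is affine in $p_x$, the same holds for $\log\gamma'$. Using two different points $x$, we conclude that $\gamma$ is of class $C^{1+\mathrm{bv}}$.

Let $x$ be the repelling fixed point of $\gamma$. We may take $\alpha_x$ and $\beta_x$ to be the coordinates along the first two eigenvectors of $\rho(\gamma)$. Then
\begin{equation}\label{eq:scaling}
p_x\circ\gamma=e^{-\ell_1(\gamma)}p_x,
\end{equation}
where the factor is positive because $\gamma$ preserves the orientation of $\mathcal{C}$. This is the scaling law for potentials in \cite[\S7.3]{HS}. It gives the stated derivative.

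In a Fuchsian action, $\gamma$ and $\gamma^{-1}$ have the same derivative at their respective attracting fixed points. These derivatives are invariant under $C^1$ conjugacy, which proves the third assertion. For $n=3$, Goldman's coordinates \cite{Go90} allow one to prescribe the eigenvalues of a simple closed curve arbitrarily, so that $a_1/a_2\neq a_2/a_3$.
\end{proof}

\begin{rmk}\label{rmk:recover}
Let $x$ be the repelling fixed point of $\gamma$, so that $(\gamma^i)$ escapes to $x$. By \eqref{eq:cocycle} and \eqref{eq:scaling},
\[
\|c_{p_x}-c_{\gamma^i}\|_J=\|c_{p_x}\|_{\gamma^iJ}\longrightarrow0
\]
for each arc $J$ not containing $x$. So the limit studied in \S\ref{sec:rigidity} is the $\lambda$-length function of the Goncharov--Shen potential at $x$. What fails in these examples is its independence of $x$.
\end{rmk}

\section{Applications}\label{sec:applications}

\subsection{The deformation space of maximal actions}

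\begin{cor}
The actions of class $C^2$ with Euler number $|\chi(S)|$, taken up to conjugacy by orientation-preserving $C^2$ diffeomorphisms, are in natural bijection with the Teichm\"uller space of $S$. The same holds with $C^{1+\mathrm{ac}}$ in place of $C^2$.
\end{cor}

\begin{proof}
The conjugacy $H$ constructed above preserves orientation, so each class contains a Fuchsian action. The derivatives at attracting fixed points determine its marked length spectrum, and hence its point in Teichm\"uller space.
\end{proof}

\subsection{Smoothable Anosov foliations}

Barbot \cite{Ba95} proved that, up to orbit equivalence and finite covers, suspensions and geodesic flows are the only Anosov flows on closed $3$-manifolds whose weak stable foliation is transversely projective. Theorem~\ref{thm:D} is therefore a consequence of the following.

\begin{thm}\label{thm:anosov}
Let $\Phi$ be a smooth Anosov flow on a closed $3$-manifold $M$. If its weak stable foliation $\mathcal{F}$ is homeomorphic to a foliation of class $C^2$, then $\mathcal{F}$ is transversely projective.
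\end{thm}

\begin{proof}
We follow \S\ref{sec:rigidity}, with strong stable arcs in the role of horocycles, and work in the universal cover $\widetilde M$. We use two standard facts; see \cite{Ba95}. Each weak stable leaf in $\widetilde M$ is, by means of the flow, the product of a strong stable leaf and $\R$. No weak stable leaf meets a connected transversal twice. The leaf space $\mathcal{L}$ is thus a one-manifold, possibly non-Hausdorff, and the given homeomorphism endows it with a $\pi_1(M)$-invariant $C^2$ structure.

\smallskip
\emph{Boxes.} Cover $M$ by finitely many small open foliation boxes, whose plaques are obtained by flowing short strong stable arcs for a short time. Choose them with closures inside charts of the $C^2$ foliation. Each lifted box $U$ carries a transverse coordinate $\tau_U$, chosen equivariantly, which we also regard as a coordinate on the set of leaves meeting $U$. Up to deck transformations there are finitely many intersecting pairs of boxes. So by \eqref{eq:C2} there is a non-decreasing function $\eta$, with $\eta(r)\to0$ as $r\to0$, such that
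\begin{equation}\label{eq:boxes}
\|c_{\tau_{U'}}-c_{\tau_U}\|_J\leq\eta(|\tau_UJ|)\,|\tau_UJ|
\end{equation}
whenever $J$ is the set of leaves through a strong unstable arc in $U\cap U'$. By \eqref{eq:cocycle}, the left side does not depend on the $C^2$ parametrization of $J$ used to define it.

Fix $\delta>0$ such that every ball of radius $\delta$ lies in a box. For $m\in\widetilde M$, let $U(m)$ be a box containing the ball of radius $\delta$ about $m$.

Let $K$ be a non-degenerate compact strong stable arc. Choose a compact interval $J\subset\mathcal{L}$ with the leaf of $K$ in its interior. Take it so small that the strong unstable arc of radius one about each point of $K$ meets all the leaves of $J$. The backward flow preserves each weak stable leaf and contracts these unstable arcs. So for large $t$ and all $m\in K$, the coordinate $\tau_{U(\Phi_{-t}m)}$ is defined on $J$. By uniform continuity, the length of its image tends to zero uniformly in $m$.

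\smallskip
\emph{Claim.} As $t\to\infty$, the distortion of $\tau_{U(\Phi_{-t}m)}$ converges uniformly on $J\times J$. The limit depends neither on $m\in K$ nor on the choice of boxes.

\smallskip
To prove this, fix a small $\varepsilon>0$ and a large $t_0$, and let $t_n=t_0+n\varepsilon$. Cut $\Phi_{-t_n}K$ into arcs with lengths in $[\varepsilon,2\varepsilon]$. Write these arcs as $\Phi_{-t_n}K_{n,j}$, let $m_{n,j}$ be their initial points, and put $U_{n,j}=U(m_{n,j})$. The lengths $|K_{n,j}|$ decay exponentially in $n$.

If $\varepsilon$ is small, neighbours give points at distance less than $\delta/2$. If $t_0$ is large, the corresponding two boxes both contain the unstable arc through $m_{n,j}$ which represents $J$. By \eqref{eq:boxes}, Lemma~\ref{lem:splitting} applies to the distortions $v_{n,j}$ of the coordinates $\tau_{U_{n,j}}$, with
\begin{equation}\label{eq:anosovsum}
\sigma_n\leq\eta\Bigl(\max_j|\tau_{U_{n,j}}J|\Bigr)\sum_j|\tau_{U_{n,j}}J|.
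\end{equation}

We show that the intervals $\tau_{U_{n,j}}J\subset\R$ have bounded overlap. Fix one of finitely many representative boxes $U$, a real number $z$, and the plaque $\Pi=\{\tau_U=z\}$. Suppose that $U_{n,j}=gU$ with $g\in\pi_1(M)$, and that $z\in\tau_{U_{n,j}}J$. Then $g\Pi$ meets the unstable arc through $m_{n,j}$ which represents $J$. So $g\Phi_{t_n}\Pi$ meets the closed $1$-neighbourhood of $K$. The diameter of $\Phi_t\Pi$ is bounded for $t\geq0$, so by proper discontinuity and cocompactness the number of such $g$ is bounded. Each box meets a strong stable leaf in at most one arc, of bounded length, so each $g$ occurs for a bounded number of $j$.

The intervals $\tau_{U_{n,j}}J$ lie in a bounded subset of $\R$. Hence the sum in \eqref{eq:anosovsum} is bounded, and $\sigma_n\to0$. By Lemma~\ref{lem:splitting}, the $v_{n,j}$ converge to a single limit, uniformly in $j$. Every point $\Phi_{-t}m$ with $m\in K$ and $t\in[t_n,t_{n+1}]$ is within $\delta/2$ of some $m_{n,j}$. One more use of \eqref{eq:boxes} proves the claim.

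\smallskip
\emph{The atlas.} By the claim and Lemma~\ref{lem:potential}, each $m\in\widetilde M$ determines a germ of coordinate on $\mathcal{L}$ at the leaf of $m$, up to M\"obius transformations. This germ does not change when $m$ moves along the flow. By the claim, it does not change when $m$ moves along a strong stable leaf. So it depends only on the weak stable leaf of $m$.

Let $p$ be the coordinate on the interior of $J$ obtained from a point $m\in K$. Any leaf in the interior of $J$ contains a point $m'$ on the strong unstable leaf of $m$. Since $d(\Phi_{-t}m,\Phi_{-t}m')\to0$, inequality \eqref{eq:boxes} shows that the germ determined by $m'$ is the germ of $p$. Therefore the coordinates $p$ form a projective atlas on $\mathcal{L}$. It is $\pi_1(M)$-invariant, because the limits do not depend on the choice of boxes. This is a transverse projective structure on $\mathcal{F}$.
\end{proof}

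\end{document}
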